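# Optimal differentiability for strongly coupled systems of p-Laplace type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal interior Sobolev regularity of weak solutions to the symmetric $p$-Laplace system and the $p$-Stokes system, in every dimension and for every $p\ne2$. Difference quotients give one square-integrable derivative of $|E|^{p/2-1}E$, where $E$ is the strain. We prove that it has $\theta/2$ derivatives for every $\theta<1+\min\{p,p'\}$, and we show by explicit solutions that the endpoint fails. For $p>2$, solutions belong to $W^{\gamma,p}_{loc}$ exactly in the range $\gamma<p'+1/p$. This holds, and is optimal, for the $p$-Poisson equation as well. The proof rests on a Stroock–Varopoulos inequality of order greater than two. Together with the fractional Korn inequality, it also gives an explicit gain of differentiability for the nonlinear nonlocal system of peridynamics.

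## 1. Introduction and statement of main results

This paper concerns the differentiability of weak solutions to

$$-\operatorname{div}\big(|E|^{p-2}E\big)+\nabla\pi=f\quad\text{in }\Omega, \tag{1.1}$$

where $\Omega\subset\mathbb R^d$ is open, $d\ge2$ and $1<p<\infty$. We consider three settings.

- **(S)** The symmetric $p$-Laplace system: $E=(\nabla u)_{sym}$ and $\pi=0$.
- **(St)** The $p$-Stokes system: $E=(\nabla u)_{sym}$ and $\operatorname{div}u=0$.
- **(G)** The $p$-Laplace equation or system: $E=\nabla u$ and $\pi=0$, where $u$ has any number of components.

A *weak solution* is a pair $u\in W^{1,p}_{loc}$, $\pi\in L^{p'}_{loc}$ satisfying (1.1) in distributions. For a number, vector or matrix $\xi$ and $\lambda>0$ we write $\xi^{\langle\lambda\rangle}=|\xi|^{\lambda-1}\xi$. Throughout,

$$p'=\frac p{p-1},\qquad q=\min\{p,p'\}.$$

System (S) is the local counterpart of the peridynamic system studied by Scott and Mengesha [SM]. In (S) and (St), the subsolution argument behind Uhlenbeck's theorem [U] is not available. The basic tool that remains is the method of difference quotients. For sufficiently regular $f$ it yields

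$$E^{\langle p/2\rangle}\in W^{1,2}_{loc}, \tag{1.2}$$

and, when $p>2$, it yields $u\in W^{\gamma,p}_{loc}$ for $\gamma<1+2/p$. These estimates go back to [Si, BI, Na]; see [BS, GP] for refinements. Gehring's lemma improves the integrability in (1.2) by a small unspecified amount. *The question is how much regularity solutions have beyond (1.2).* Our main result answers it.

**Theorem 1.1 (Optimal differentiability).** *Let $p\neq2$ and $f\in W^{1,p'}_{loc}(\Omega)$. Let $u$ be a weak solution of (1.1) in any of the three settings. Then for every $2<\theta<1+q$,*

$$E^{\langle p/2\rangle}\in W^{\theta/2,2}_{loc}(\Omega),\qquad E^{\langle p/\theta\rangle}\in W^{1,\theta}_{loc}(\Omega). \tag{1.3}$$

*For every ball $B$ with $2B\Subset\Omega$,*

$$\|E^{\langle p/2\rangle}\|^2_{W^{\theta/2,2}(B)}+\|E^{\langle p/\theta\rangle}\|^\theta_{W^{1,\theta}(B)}\le C\Big(\|u\|^p_{W^{1,p}(2B)}+\|f\|^{p'}_{W^{1,p'}(2B)}\Big), \tag{1.4}$$

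*where $C$ depends only on $p$, $\theta$, $B$ and the dimensions. If $p>2$, then moreover*

$$u\in W^{\gamma,p}_{loc}(\Omega)\quad\text{for every }\gamma<p'+\frac1p. \tag{1.5}$$

*These ranges are optimal in (S) and (St) for every $p\ne2$, and in (G) for every $p>2$. In each case there is a solution with constant $f$ for which both inclusions in (1.3) fail at $\theta=1+q$. For $p>2$ it also violates (1.5) at $\gamma=p'+1/p$.*

Much is known in setting (G) by methods special to the full gradient. There are weighted Hessian estimates [CM, DPZZ], Besov estimates for the stress in the plane [BDW], and higher regularity of large powers of the gradient [NT]. To our knowledge, (1.3) and (1.5) are nevertheless new for general $p$ and $d$, even for the scalar equation.

Statement (1.5) says that the profile $|x_1|^{p'}$ is extremal in the Sobolev scale. The corresponding question in the Hölder scale is the $C^{p'}$ conjecture [ATU, MWZ]. That conjecture does not imply (1.5), since it gives only $p'$ derivatives.

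The classical proof of (1.2) tests the equation with $-\Delta u$. We test it, in effect, with $(-\Delta)^{\theta/2}u$ for some $\theta>2$. This is possible because of the following inequality.

**Theorem 1.2 (A Stroock–Varopoulos inequality of order greater than two).** *Let $p\ne2$ and $2<\theta<1+q$. There is $c=c(d,p,\theta)>0$ such that every real $g\in C_c^\infty(\mathbb R^d)$ satisfies*

$$\int_{\mathbb R^d}g^{\langle p-1\rangle}\,(-\Delta)^{\theta/2}g\,dx\ \ge\ c\int_{\mathbb R^d}\big|\nabla g^{\langle p/\theta\rangle}\big|^\theta dx.$$

For $\theta\le2$, positivity of the left-hand side is classical and reflects the Markov property of the semigroup [LS]. For $\theta>2$ that property is lost. Indeed, Langer and Maz'ya [LM] showed that differential operators of order greater than two do not generate contractive semigroups on $L^p$ when $p\ne2$. Theorem 1.2 shows that positivity persists in an interval of fractional orders.

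The proof counts the intervals on which a function crosses between two levels. Related level-set arguments appear in the nonlocal characterizations of Sobolev norms in [Ng, AGMP].

Our last result concerns the nonlocal system of [SM]. Set

$$\mathcal D(u)(x,y)=(u(x)-u(y))\cdot\frac{x-y}{|x-y|},\qquad [u]^p_{\mathcal X^s_p}=\iint\frac{|\mathcal D(u)|^p}{|x-y|^{d+sp}}\,dx\,dy.$$

Let $\mathcal X^s_p(\mathbb R^d)$ be the space of $L^p$ vector fields for which this seminorm is finite. The system is

$$\int_{\mathbb R^d}\!\int_{\mathbb R^d}\mathcal D(u)^{\langle p-1\rangle}\,\mathcal D(\varphi)\,\frac{A(x,y)}{|x-y|^{d+sp}}\,dx\,dy=\int_{\mathbb R^d}F\cdot\varphi\,dx\quad\text{for all }\varphi\in C_c^\infty. \tag{1.6}$$

For measurable elliptic $A$, Scott and Mengesha obtain a small gain $u\in W^{s+\varepsilon,p}_{loc}$ on bounded domains. For translation-invariant coefficients on the whole space we obtain an explicit gain.

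**Theorem 1.3.** *Let $p>2$ and $0<s<1$. Let $A(x,y)=a(x-y)$, where $a$ is even, measurable and bounded between two positive constants. If $F\in W^{2,p'}(\mathbb R^d;\mathbb R^d)$ and $u\in\mathcal X^s_p(\mathbb R^d)$ solves (1.6), then*

$$u\in W^{\gamma,p}(\mathbb R^d;\mathbb R^d)\quad\text{for every }\gamma<s+\frac1p+\frac1{p-1}.$$

*In particular, $u$ is Hölder continuous if $d<sp+1+p'$. This covers all $s$ when $d=2$, and all $s>3-2\sqrt2$ when $d=3$.*

Testing with a single difference, as is done for the scalar equation in [BL, DKLN], would give $s+2/p$ here. We do not claim that Theorem 1.3 is optimal. Nor do our results give everywhere continuity of the gradient when $d\ge3$.

Section 2 collects standard facts about differences. Section 3 proves Theorem 1.2, in a form that applies to nonsmooth functions. Section 4 proves Theorem 1.1 and gives applications, and Section 5 treats the nonlocal system. Two elementary inequalities are proved in the appendix.

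## 2. Preliminaries: differences and signed powers

We write $\delta_hv=v(\cdot+he_j)-v$, where $e_j$ is a coordinate direction. All estimates are meant for every $j$.

We use the following characterization of Besov spaces [T, §2.5]. Suppose that $v\in L^r(\mathbb R^d)$, $1\le r\le\infty$, and that $\|\delta_h^mv\|_r\le Ch^\beta$ for $0<h\le1$, where $0<\beta<m$. Then $v\in B^\beta_{r,\infty}$. Hence $v\in W^{\gamma,r}$ for all $\gamma<\beta$ if $r<\infty$, and $v\in C^\beta$ if $r=\infty$ and $\beta\notin\mathbb N$.

Let $\mathbb S$ be the unit sphere of a Euclidean space. By homogeneity and rotation invariance, for each $\lambda>0$ there is $c_\lambda>0$ such that

$$\xi^{\langle\lambda\rangle}=c_\lambda\int_{\mathbb S}(\xi\cdot Z)^{\langle\lambda\rangle}Z\,dZ. \tag{2.1}$$

The standard monotonicity inequalities and Hölder's inequality give, for $v,w\in L^r$ with $1<r<\infty$,

$$\|v-w\|_r\le C\Big(\int(v^{\langle r-1\rangle}-w^{\langle r-1\rangle})\cdot(v-w)\Big)^{1/\max\{r,2\}}. \tag{2.2}$$

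Here $C$ depends only on $r$ and a bound for $\|v\|_r+\|w\|_r$. The integrand on the right is nonnegative.

We also use Korn's inequalities in $L^p$ and the following form of Nečas's inequality on a ball $B$ [G, Chapter III]. Fix $\chi\in C_c^\infty(B)$ with $\int\chi=1$. If $\rho\in L^{p'}(B)$ and $\nabla\rho=\operatorname{div}S+k$ in $B$, then

$$\|\rho\|_{p'}\le C\Big(\|S\|_{p'}+\|k\|_{p'}+\Big|\int\chi\rho\Big|\Big). \tag{2.3}$$

The next lemma says that the smoothness of two factors adds up in their pairing.

**Lemma 2.1.** *Let $U\in L^p(\mathbb R^d)$ and $S\in L^{p'}(\mathbb R^d)$ satisfy $\|\delta_h^2U\|_p\|\delta_h^2S\|_{p'}\le Kh^\beta$ for $0<h\le1$. Put $P(h)=\int\delta_hU\cdot\delta_hS$.*

1. *If $\beta\in(0,2)\setminus\{1\}$, then $|P(h)|\le Ch^\beta$.*
2. *If $\beta\in(2,3)$, there is $L$ with $|L|\le C$ such that $|P(h)-Lh^2|\le Ch^\beta$.*

*The constant $C$ depends only on $\beta$, $K$ and $\|U\|_p\|S\|_{p'}$.*

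*Proof.* The function $k(t)=\int U(x+te_j)\cdot S(x)\,dx$ is bounded and continuous, and

$$\delta_h^4k(t)=\int\delta_h^2U(x+te_j)\cdot\delta_{-h}^2S(x)\,dx.$$

Thus $\|\delta_h^4k\|_\infty\le Kh^\beta$, and so $k\in C^\beta(\mathbb R)$. Since $P(h)=2k(0)-k(h)-k(-h)$, both claims follow from Taylor's formula. In the second, $L=-k''(0)$. ∎

## 3. A Stroock–Varopoulos-type inequality

### 3.1. An upper bound by crossings

Define

$$\kappa(t)=\int_{|t|}^1\frac{1-\tau}\tau\,d\tau=\log\frac1{|t|}-1+|t|,\qquad 0<|t|\le1.$$

This is an even probability density on $[-1,1]$, and it belongs to $L^r$ for every $r<\infty$.

**Lemma 3.1.** *Let $G:\mathbb R\to\mathbb R$ be locally absolutely continuous. Let $w\ge0$ be a locally integrable Borel function with primitive $\Phi$. Then for every $h>0$,*

$$\int_{\mathbb R}\delta_hG\;\delta_h\Phi(G)\,dx\le h^2\int_{\{G'\ne0\}}|G'|^2\int_{-1}^1w\big(G+h|G'|t\big)\,\kappa(t)\,dt\,dx.$$

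*Proof.* For $y_1\le y_2$ we have

$$(y_2-y_1)\big(\Phi(y_2)-\Phi(y_1)\big)=\iint_{y_1\le b<a\le y_2}\big(w(a)+w(b)\big)\,da\,db.$$

Let $X_{a,b}$ be the set of $x$ for which one of the numbers $G(x)$, $G(x+h)$ is at most $b$ and the other is at least $a$. By Tonelli's theorem,

$$\int\delta_hG\;\delta_h\Phi(G)\,dx=\iint_{b<a}\big(w(a)+w(b)\big)\,|X_{a,b}|\,da\,db. \tag{3.1}$$

Call a bounded component $(x_1,x_2)$ of the open set $\{b<G<a\}$ a *crossing* if $\{G(x_1),G(x_2)\}=\{a,b\}$. If $x\in X_{a,b}$, then by continuity $[x,x+h]$ contains a crossing. For a given crossing, the set of such $x$ has measure at most $(h-(x_2-x_1))_+$. Since $a-b\le\int_{x_1}^{x_2}|G'|$,

$$(a-b)\big(h-(x_2-x_1)\big)\le\int_{x_1}^{x_2}\big(h|G'|-(a-b)\big)\,dx.$$

The crossings are disjoint, so summing over them gives

$$|X_{a,b}|\le\int_{\{b<G<a\}}\frac{\big(h|G'|-(a-b)\big)_+}{a-b}\,dx.$$

Insert this in (3.1) and integrate first in $a$ and $b$. Fix $x$, and write $y=G(x)$ and $\rho=h|G'(x)|>0$. The term containing $w(a)$ equals

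$$\int_y^{y+\rho}w(a)\int_{a-y}^{\rho}\frac{\rho-\ell}{\ell}\,d\ell\,da=\rho^2\int_0^1w(y+\rho t)\,\kappa(t)\,dt.$$

The term containing $w(b)$ gives the same integral over $(-1,0)$. ∎

### 3.2. The range of exponents

The restriction $\theta<1+q$ enters through the next lemma.

**Lemma 3.2.** *Let $1<q<2$ and $0<\nu<q-1$. For $\varepsilon\ge0$ set*

$$H(\varepsilon)=\int_\varepsilon^\infty\int_{-1}^1\big(1-|1+\rho t|^{q-2}\big)\,\kappa(t)\,dt\,\frac{d\rho}{\rho^{1+\nu}}.$$

*Then $H\ge0$, and $H(\varepsilon)\to H(0)\in(0,\infty)$ as $\varepsilon\to0$.*

*Proof.* Put

$$D(z)=2-(1+z)^{q-2}-|1-z|^{q-2},\qquad K(\varepsilon)=\int_\varepsilon^\infty D(z)\,z^{-1-\nu}\,dz.$$

The integral $K(0)$ converges absolutely, so $K$ is bounded and continuous. By Fubini's theorem,

$$H(\varepsilon)=\int_0^1\kappa(t)\,t^\nu K(\varepsilon t)\,dt.$$

It therefore suffices to show that $K\ge0$ and $K(0)>0$.

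Since $\nu<1$, we have the absolutely convergent representation

$$K(0)=\int_{\mathbb R}\frac{1-|y|^{q-2}}{|1-y|^{1+\nu}}\,dy.$$

We make the usual substitution $y\mapsto1/y$ on $\{|y|>1\}$ and obtain

$$K(0)=\int_{-1}^1\frac{\big(1-|y|^{q-2}\big)\big(1-|y|^{\nu+1-q}\big)}{|1-y|^{1+\nu}}\,dy.$$

Both exponents in the numerator are negative, so $K(0)>0$.

By convexity, $D<0$ on $(0,1)$. On $(1,\infty)$ it increases from $-\infty$ to $2$. Thus $D$ changes sign exactly once. Consequently $K$ first increases from $K(0)>0$ and then decreases to $0$, which proves $K\ge0$. ∎

### 3.3. The main estimate

Let $(\Xi,m)$ be a $\sigma$-finite measure space. In the following proposition, norms and integrals are taken over $\mathbb R\times\Xi$. Differences and derivatives act on the first variable.

**Proposition 3.3.** *Let $p\ne2$, $2<\theta<1+q$ and $\theta_1>\theta$. For a real function $g\in L^p(\mathbb R\times\Xi)$ put*

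$$J(h)=\int\delta_hg\;\delta_hg^{\langle p-1\rangle},\qquad V=g^{\langle p/2\rangle},\qquad W=g^{\langle p/\theta\rangle}.$$

*Suppose there are constants $L$ and $M$ such that*

$$|J(h)-Lh^2|\le Mh^{\theta_1}\qquad\text{for }0<h\le1. \tag{3.2}$$

*Let $N=M+\|g\|_p^p$. Then $W$ is weakly differentiable, and*

$$c\,\|W'\|_\theta^\theta\le\int_0^\infty\frac{Lh^2-J(h)}{h^{1+\theta}}\,dh\le CN. \tag{3.3}$$

*Moreover, for $0<h\le1$,*

$$\|\delta_h^2V\|_2^2\le CNh^\theta,\qquad\text{and}\qquad\|\delta_h^2g\|_p^p\le CNh^\theta\quad\text{if }p>2. \tag{3.4}$$

*The positive constants $c$ and $C$ depend only on $p$, $\theta$ and $\theta_1$.*

*Proof.* Since $0\le J\le4\|g\|_p^p$, assumption (3.2) gives $0\le L\le4N$. Hence the integral in (3.3) converges absolutely and is at most $CN$.

**Step 1: reduction to the exponent $q$.** Set $G=g$ if $p<2$, and $G=g^{\langle p-1\rangle}$ if $p>2$. In both cases

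$$J(h)=\int\delta_hG\;\delta_hG^{\langle q-1\rangle},\qquad V=G^{\langle q/2\rangle},\qquad W=G^{\langle q/\theta\rangle}.$$

Let $b_q=4(q-1)/q^2$. The Cauchy–Schwarz inequality gives

$$b_q\big(a^{\langle q/2\rangle}-b^{\langle q/2\rangle}\big)^2\le(a-b)\big(a^{\langle q-1\rangle}-b^{\langle q-1\rangle}\big).$$

Thus $b_q\|\delta_hV\|_2^2\le J(h)$. Dividing by $h^2$ and letting $h\to0$, we find that $V'\in L^2$ and $b_q\|V'\|_2^2\le L$.

Since $2/q>1$, the function $G=V^{\langle2/q\rangle}$ is locally absolutely continuous on almost every line. Both $G'$ and $V'$ vanish almost everywhere on $\{G=0\}$, and

$$(q-1)\int_{\{G\ne0\}}|G|^{q-2}|G'|^2=b_q\|V'\|_2^2\le L. \tag{3.5}$$

**Step 2: proof of (3.3).** Apply Lemma 3.1 on each line with $w(y)=(q-1)|y|^{q-2}$. Write $R=|G'/G|$ on $\{G\ne0\}$. Using (3.5) and the evenness of $\kappa$, we obtain

$$Lh^2-J(h)\ge(q-1)\,h^2\int_{\{G\ne0\}}|G|^{q-2}|G'|^2\int_{-1}^1\big(1-|1+hRt|^{q-2}\big)\,\kappa(t)\,dt.$$

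The inner integral is bounded uniformly in $hR$. This is clear for $hR\le1/2$, and it follows from Hölder's inequality otherwise.

We may therefore multiply by $h^{-1-\theta}$, integrate over $h>\varepsilon$ and use Fubini's theorem. With $\nu=\theta-2$ and the substitution $\rho=hR$, this gives

$$\int_\varepsilon^\infty\frac{Lh^2-J(h)}{h^{1+\theta}}\,dh\ge(q-1)\int_{\{G\ne0\}}|G|^{q-\theta}|G'|^\theta\,H(\varepsilon R).$$

By Lemma 3.2 the integrand on the right is nonnegative. Fatou's lemma yields

$$(q-1)H(0)\int_{\{G\ne0\}}|G|^{q-\theta}|G'|^\theta\le\int_0^\infty\frac{Lh^2-J(h)}{h^{1+\theta}}\,dh.$$

As $\varepsilon\to0$, the functions $(G^2+\varepsilon^2)^{(q/\theta-1)/2}G$ converge to $W$ in $L^\theta$. Their derivatives are bounded by $|G|^{q/\theta-1}|G'|\,\mathbf 1_{\{G\ne0\}}$. This proves (3.3).

**Step 3: proof of (3.4).** Inequality (A.1) of the appendix and (3.3) give

$$J(h)-b_q\|\delta_hV\|_2^2\le C\|\delta_hW\|_\theta^\theta\le CNh^\theta.$$

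Combining this with (3.5) and (3.2),

$$b_q\big(h^2\|V'\|_2^2-\|\delta_hV\|_2^2\big)\le Lh^2-J(h)+CNh^\theta\le CNh^\theta.$$

There is $c>0$ with $y^2-\sin^2y\ge c\sin^4y$ for all real $y$. By Plancherel's theorem, the left-hand side above therefore controls $\|\delta_h^2V\|_2^2$. This is the first bound in (3.4). If $p>2$, inequality (A.2) gives

$$\|\delta_h^2g\|_p^p\le C\|\delta_h^2V\|_2^2+C\|\delta_hW\|_\theta^\theta\le CNh^\theta,$$

which is the second. ∎

*Proof of Theorem 1.2.* Fix a unit vector $\omega$ and take differences in the direction $\omega$, with $\Xi=\omega^\perp$. Then

$$J(h)=\int g^{\langle p-1\rangle}\big(2g-g(\cdot+h\omega)-g(\cdot-h\omega)\big)\,dx.$$

So (3.2) holds with $\theta_1=4$ and $L=-\int g^{\langle p-1\rangle}\partial_\omega^2g$.

The integral in (3.3) is the pairing of $g^{\langle p-1\rangle}$ with a Fourier multiplier applied to $g$. The symbol of this multiplier is

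$$\int_0^\infty\Big(h^2(\xi\cdot\omega)^2-4\sin^2\frac{h\,\xi\cdot\omega}2\Big)\frac{dh}{h^{1+\theta}}=c(\theta)\,|\xi\cdot\omega|^\theta,\qquad c(\theta)>0.$$

Averaging (3.3) over $\omega$ proves the theorem. ∎

## 4. Optimal differentiability for the local systems

### 4.1. Proof of the estimates in Theorem 1.1

The system is invariant under $(u,\pi,f)\mapsto(\lambda u,\lambda^{p-1}\pi,\lambda^{p-1}f)$. We may therefore assume that the sum of norms on the right of (1.4) equals $1$. After subtracting a constant from $\pi$, inequality (2.3) bounds $\|\pi\|_{L^{p'}(2B)}$. Set

$$\sigma=E^{\langle p-1\rangle},\qquad T=\sigma-\pi I,$$

so that $-\operatorname{div}T=f$. In setting (G) we simply put $T=\sigma$.

**Step 1: a localized identity.** Let $B'\Subset2B$ be a concentric ball. Take a nonnegative smooth cutoff, compactly supported in $2B$ and equal to $1$ near $\overline{B'}$. Let $\zeta$ be a power of it so high that both $\zeta$ and $\eta=\zeta^{p-1}$ are of class $C^3$. Then $(\zeta E)^{\langle p-1\rangle}=\eta\sigma$. Define

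$$J(h)=\int_{\mathbb R^d}\delta_h(\zeta E):\delta_h(\eta\sigma)\,dx.$$

We may replace $\sigma$ by $T$ in this integral, because $E$ is trace free whenever $\pi$ is present. We may then replace $E$ by $\nabla u$, because $T$ is symmetric in settings (S) and (St). Now

$$\zeta\nabla u=\nabla(\zeta u)-u\otimes\nabla\zeta,\qquad-\operatorname{div}(\eta T)=\eta f-T\nabla\eta.$$

Integration by parts gives

$$J(h)=\int\delta_h(\zeta u)\cdot\delta_h(\eta f-T\nabla\eta)\,dx-\int\delta_h(u\otimes\nabla\zeta):\delta_h(\eta T)\,dx. \tag{4.1}$$

No derivative of $u$ appears in the first factors on the right.

**Step 2: expansion of $J$.** For $0\le\beta\le2$, say that $(\mathrm P_\beta)$ holds if, for every concentric ball $B'\Subset2B$ and all small $h>0$,

$$\int_{B'}\delta_hE:\delta_h\sigma\,dx\le Ch^\beta.$$

Clearly $(\mathrm P_0)$ holds. Assume $(\mathrm P_\beta)$, and put

$$a=\frac\beta{\max\{p,2\}}\le1,\qquad b=\frac\beta{\max\{p',2\}}\le1.$$

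Apply (2.2) to $E$ with $r=p$, and to $\sigma$ with $r=p'$. On each such ball this gives $\|\delta_hE\|_p\le Ch^a$ and $\|\delta_h\sigma\|_{p'}\le Ch^b$. Korn's inequality, applied to $\delta_hu$, gives $\|\delta_h\nabla u\|_p\le Ch^a$.

In setting (St) we also have

$$\nabla\delta_h\pi=\operatorname{div}\delta_h\sigma+\delta_hf,\qquad\Big|\int\chi\,\delta_h\pi\Big|=\Big|\int\pi\,\delta_{-h}\chi\Big|\le Ch.$$

Hence (2.3) gives $\|\delta_h\pi\|_{p'}\le Ch^b$.

Let $U$ denote either of $\zeta u$ and $u\otimes\nabla\zeta$. Let $S$ denote either of $\eta f-T\nabla\eta$ and $\eta T$. For $0<h\le1$, the preceding bounds imply

$$\|\delta_h^2U\|_p\le h\|\delta_h\nabla U\|_p\le Ch^{1+a},\qquad\|\delta_h^2S\|_{p'}\le Ch^b. \tag{4.2}$$

So Lemma 2.1 applies to both terms of (4.1), with any noninteger exponent not exceeding

$$\beta^*=1+a+b=1+\beta\Big(\frac12+\frac1{q'}\Big),\qquad q'=\max\{p,p'\}.$$

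The integrand defining $J$ is nonnegative, and for small $h$ it equals $\delta_hE:\delta_h\sigma$ on $B'$. If $\beta^*\le2$, we thus obtain $(\mathrm P_{\beta'})$ for every $\beta'<\beta^*$. If $\beta^*>2$, we obtain $(\mathrm P_2)$.

For $0\le\beta\le2$ we have $\beta^*-\beta\ge2/q'$. Hence $(\mathrm P_2)$ is reached after finitely many steps; this recovers (1.2). One more step, with $\beta=2$, gives

$$|J(h)-Lh^2|\le Ch^{\theta_1}\quad(0<h\le1),\qquad\theta_1=2+\frac2{q'}\in(2,3). \tag{4.3}$$

Since $q<2$, we have $2/q'=2(q-1)/q>q-1$. Therefore $\theta_1>1+q$.

**Step 3: conclusion.** Take $B'=B$, and let $\mathbb S$ be the unit sphere in the space of matrices. Define

$$g(x,Z)=\zeta(x)E(x):Z,\qquad(x,Z)\in\mathbb R^d\times\mathbb S.$$

By (2.1),

$$J(h)=c_{p-1}\int_{\mathbb S}\int_{\mathbb R^d}\delta_hg\;\delta_hg^{\langle p-1\rangle}\,dx\,dZ.$$

In view of (4.3), Proposition 3.3 applies in each coordinate direction, with $\Xi=\mathbb R^{d-1}\times\mathbb S$.

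By (2.1) again, $(\zeta E)^{\langle\lambda\rangle}=c_\lambda\int_{\mathbb S}g^{\langle\lambda\rangle}Z\,dZ$. We use this with $\lambda=p/\theta$ and $\lambda=p/2$. For every $2<\theta<1+q$, Minkowski's inequality gives

$$\big\|\nabla(\zeta E)^{\langle p/\theta\rangle}\big\|_\theta\le C,\qquad\big\|\delta_h^2(\zeta E)^{\langle p/2\rangle}\big\|_2\le Ch^{\theta/2}.$$

Applying the second bound with a slightly larger $\theta$ proves (1.3) and (1.4).

Now let $p>2$. The same argument with $\lambda=1$ gives $\|\delta_h^2(\zeta E)\|_p\le Ch^{\theta/p}$. By (4.2),

$$\|\delta_h^2(u\otimes\nabla\zeta)\|_p\le Ch^{1+2/p}\le Ch^{\theta/p}.$$

The strain of $\zeta u$ is the sum of $\zeta E$ and $u\otimes\nabla\zeta$, the latter symmetrized in settings (S) and (St). Korn's inequality on $\mathbb R^d$ therefore yields

$$\|\delta_h^2\nabla(\zeta u)\|_p\le Ch^{\theta/p}.$$

Thus $\zeta u\in W^{\gamma,p}$ for every $\gamma<1+\theta/p$. Since $1+(1+p')/p=p'+1/p$, this proves (1.5). ∎

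### 4.2. Optimality

For $0<\lambda<1$, the function $x_1^{\langle\lambda\rangle}$ belongs to $W^{\gamma,r}$ near the hyperplane $\{x_1=0\}$ if and only if $\gamma<\lambda+1/r$. Suppose that a solution satisfies

$$E=x_1^{\langle q/p\rangle}E_0\qquad\text{for a constant matrix }E_0\ne0. \tag{4.4}$$

Then $E^{\langle p/2\rangle}$ is a multiple of $x_1^{\langle q/2\rangle}$, and $E^{\langle p/\theta\rangle}$ is a multiple of $x_1^{\langle q/\theta\rangle}$. Both inclusions in (1.3) then fail at $\theta=1+q$. It remains to exhibit solutions of the form (4.4).

*The case $p>2$: Poiseuille flow.* Let $u=|x_1|^{p'}e_2$. Then (4.4) holds, since $p'-1=q/p$. The stress $\sigma$ is linear in $x_1$, so $\operatorname{div}\sigma=c\,e_2$ for a constant $c$. Thus $u$ solves (S) with constant $f$. It solves (St) with $f=0$ and $\pi=cx_2$.

In setting (G), take $|x_1|^{p'}$ as one component of $u$ and let the others vanish. In all three settings, $\nabla u$ is a multiple of $x_1^{\langle p'-1\rangle}$. Hence (1.5) fails at $\gamma=p'+1/p$.

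*The case $p<2$: bending.* In setting (S), let

$$u=\big(-\tfrac12x_2^2,\ x_1x_2,\ 0,\dots,0\big).$$

Then $E=x_1\,e_2\otimes e_2$ and $\operatorname{div}\sigma=0$. In setting (St), let

$$u=\big(\tfrac12(x_1^2+x_2^2),\ -x_1x_2,\ 0,\dots,0\big).$$

Then $\operatorname{div}u=0$ and $E=x_1(e_1\otimes e_1-e_2\otimes e_2)$. Moreover, $\operatorname{div}\sigma=\nabla\pi$ for $\pi=2^{(p-2)/2}x_1^{\langle p-1\rangle}$. In both cases $f=0$ and (4.4) holds. This completes the proof of Theorem 1.1. ∎

### 4.3. Applications

**Corollary 4.1.** *Under the hypotheses of Theorem 1.1, the following hold.*

1. *If $d=2$, then $E^{\langle p/2\rangle}\in C^{0,\alpha}_{loc}$ for every $\alpha<(q-1)/2$.*
2. *If $d\ge3$, then $\nabla u\in L^r_{loc}$ for every $r<dp/(d-1-q)$. In particular, $u$ is locally Hölder continuous if $d<p+q+1$.*
3. *If $d\ge3$ and $p<2$, then $u\in W^{2,r}_{loc}$ for every $r<dp/(d-1)$.*
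4. *If $d\ge3$, the non-Lebesgue points of $E^{\langle p/2\rangle}$ form a set of Hausdorff dimension at most $d-1-q$.*

*Proof.* Items 1 and 2 follow from (1.3), the Sobolev embedding and Korn's inequality. Item 4 holds because a function in $W^{\theta/2,2}$ has Lebesgue points outside a set of dimension at most $d-\theta$.

For item 3, let $W=E^{\langle p/\theta\rangle}$. Since $\theta>p$, the chain rule gives

$$|\nabla^2u|\le C|\nabla E|\le C|W|^{\theta/p-1}|\nabla W|.$$

We have $W\in L^{d\theta/(d-\theta)}_{loc}$. By Hölder's inequality, $\nabla^2u\in L^r_{loc}$ with $r=dp/(d+p-\theta)$. Now let $\theta\uparrow1+p$. ∎

For comparison, (1.2) gives the values $dp/(d-2)$, $dp/(d+p-2)$ and $d-2$ in items 2, 3 and 4. For three-dimensional $p$-Stokes flow with $p>2$, the integrability of $\nabla u$ rises from $3p$ to every exponent below $3p(p-1)/(p-2)$. In the plane, Hölder continuity for the $p$-Stokes system is known [DKS], and item 1 supplies an explicit exponent.

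## 5. Higher differentiability for the nonlocal system

We use the fractional Korn inequality of Scott and Mengesha [SM, Theorem 1.1]. It states that $\mathcal X^s_p(\mathbb R^d)=W^{s,p}(\mathbb R^d;\mathbb R^d)$ and $[v]_{W^{s,p}}\le C[v]_{\mathcal X^s_p}$. Combined with the standard estimate for translations in $W^{s,p}$, it gives

$$\|\delta_hv\|_p\le Ch^s[v]_{\mathcal X^s_p}. \tag{5.1}$$

It also shows, by density, that (1.6) holds for every $\varphi\in\mathcal X^s_p(\mathbb R^d)$.

*Proof of Theorem 1.3.* Define

$$g(x,z)=\mathcal D(u)(x+z,x),\qquad dm(z)=a(z)\,|z|^{-d-sp}\,dz.$$

Then $g\in L^p(dx\,dm)$. Differences in $x$ commute with $\mathcal D$, so $\|\delta_h^kg\|_{L^p(dx\,dm)}$ is comparable to $[\delta_h^ku]_{\mathcal X^s_p}$ for every $k$.

Test (1.6) with $\varphi=\delta_{-h}\delta_hu$. Since $m$ does not depend on $x$, we get

$$J(h):=\iint\delta_hg\;\delta_hg^{\langle p-1\rangle}\,dx\,dm=\int\delta_hF\cdot\delta_hu\,dx. \tag{5.2}$$

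The right-hand side equals $\int\delta_{-h}\delta_hF\cdot u\,dx$, which is at most $Ch^2$. By (2.2), $[\delta_hu]_{\mathcal X^s_p}\le Ch^{2/p}$. Then (5.1) gives $\|\delta_h^2u\|_p\le Ch^{2/p}$ for $0<h\le1$.

We also have $\|\delta_h^2F\|_{p'}\le Ch^2$. Lemma 2.1, applied to the right-hand side of (5.2), shows that (3.2) holds with $\theta_1=2+2/p>1+p'$.

Apply Proposition 3.3 with $\Xi=\mathbb R^{d-1}\times\mathbb R^d$, carrying the product of Lebesgue measure and $m$. For every $2<\theta<1+p'$ it gives

$$[\delta_h^2u]_{\mathcal X^s_p}\le Ch^{\theta/p}.$$

A second use of (5.1) yields $\|\delta_h^3u\|_p\le Ch^{s+\theta/p}$. Since $s+\theta/p<3$, we conclude that $u\in W^{\gamma,p}$ for every $\gamma<s+(1+p')/p$. This is the asserted range.

Hölder continuity follows from the Sobolev embedding when $d<sp+1+p'$. For $d=2$ this condition always holds. For $d=3$ it reads $s>(p-2)/(p(p-1))$, and the maximum of the right-hand side over $p>2$ is $3-2\sqrt2$. ∎

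## Appendix A. Two elementary inequalities

**Lemma A.1.** *Let $2<\theta<3$, $1<q<2$ and $b_q=4(q-1)/q^2$. For all real $a$ and $b$,*

$$(a-b)\big(a^{\langle q-1\rangle}-b^{\langle q-1\rangle}\big)-b_q\big(a^{\langle q/2\rangle}-b^{\langle q/2\rangle}\big)^2\le C\big|a^{\langle q/\theta\rangle}-b^{\langle q/\theta\rangle}\big|^\theta. \tag{A.1}$$

*Let $p>2$, and for real $a_0,a_1,a_2$ write $V_i=a_i^{\langle p/2\rangle}$ and $W_i=a_i^{\langle p/\theta\rangle}$. Then*

$$|a_0-2a_1+a_2|^p\le C\big(|V_0-2V_1+V_2|^2+|W_0-W_1|^\theta+|W_2-W_1|^\theta\big). \tag{A.2}$$

*Proof.* In (A.1), symmetry and homogeneity allow us to take $a=1$ and $|b|\le1$. The right-hand side vanishes only at $b=1$, and near that point it is comparable to $|1-b|^\theta$. On the left, the terms of order $(1-b)^2$ cancel. So the left-hand side is $O(|1-b|^3)$, and (A.1) follows because $\theta<3$.

Both sides of (A.2) are homogeneous of degree $p$. Let $\varepsilon=\max\{|a_0-a_1|,|a_2-a_1|\}$.

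If $\varepsilon\ge|a_1|/2$, normalize so that $\max_i|a_i|=1$. On this compact set the three numbers are never all equal. The last two terms of (A.2) therefore have a sum bounded away from zero, while the left-hand side is bounded.

If $\varepsilon<|a_1|/2$, normalize so that $a_1=1$. Taylor's formula gives

$$V_0-2V_1+V_2=\tfrac p2(a_0-2a_1+a_2)+O(\varepsilon^2).$$

Since $|a_0-2a_1+a_2|\le1$ and $p>2$,

$$|a_0-2a_1+a_2|^p\le|a_0-2a_1+a_2|^2\le C|V_0-2V_1+V_2|^2+C\varepsilon^4.$$

Finally, $\varepsilon^4\le\varepsilon^\theta\le C\big(|W_0-W_1|^\theta+|W_2-W_1|^\theta\big)$. ∎

## References

[AGMP] C. Antonucci, M. Gobbino, M. Migliorini, N. Picenni, Optimal constants for a nonlocal approximation of Sobolev norms and total variation, *Anal. PDE* 13 (2020).

[ATU] D. Araújo, E. Teixeira, J. M. Urbano, A proof of the $C^{p'}$-regularity conjecture in the plane, *Adv. Math.* 316 (2017).

[BDW] A. Balci, L. Diening, M. Weimar, Higher order Calderón–Zygmund estimates for the $p$-Laplace equation, *J. Differential Equations* 268 (2020).

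[BI] B. Bojarski, T. Iwaniec, $p$-harmonic equation and quasiregular mappings, *Banach Center Publ.* 19 (1987).

[BL] L. Brasco, E. Lindgren, Higher Sobolev regularity for the fractional $p$-Laplace equation in the superquadratic case, *Adv. Math.* 304 (2017).

[BS] L. Brasco, F. Santambrogio, A sharp estimate à la Calderón–Zygmund for the $p$-Laplacian, *Commun. Contemp. Math.* 20 (2018).

[CM] A. Cianchi, V. Maz'ya, Second-order two-sided estimates in nonlinear elliptic problems, *Arch. Ration. Mech. Anal.* 229 (2018).

[DKLN] L. Diening, K. Kim, H.-S. Lee, S. Nowak, Higher differentiability for the fractional $p$-Laplacian, *Math. Ann.* 391 (2025).

[DKS] L. Diening, P. Kaplický, S. Schwarzacher, Campanato estimates for the generalized Stokes system, *Ann. Mat. Pura Appl.* 193 (2014).

[DPZZ] H. Dong, F. Peng, Y. R.-Y. Zhang, Y. Zhou, Hessian estimates for equations involving $p$-Laplacian via a fundamental inequality, *Adv. Math.* 370 (2020).

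[G] G. P. Galdi, *An Introduction to the Mathematical Theory of the Navier–Stokes Equations: Steady-State Problems*, 2nd ed., Springer, 2011.

[GP] F. Giannetti, A. Passarelli di Napoli, Sobolev regularity of the symmetric gradient of solutions to a class of $\phi$-Laplacian systems, arXiv:2603.05555.

[LM] M. Langer, V. Maz'ya, On $L^p$-contractivity of semigroups generated by linear partial differential operators, *J. Funct. Anal.* 164 (1999).

[LS] V. Liskevich, Yu. Semenov, Some problems on Markov semigroups, in *Schrödinger Operators, Markov Semigroups, Wavelet Analysis, Operator Algebras*, Akademie Verlag, 1996.

[MWZ] D. Ma, P. Wang, H. Zhu, The $C^{p'}$-regularity conjecture at large exponents, arXiv:2612.05326.

[Na] J. Naumann, On the differentiability of weak solutions of a degenerate system of PDE's in fluid mechanics, *Ann. Mat. Pura Appl.* 151 (1988).

[Ng] H.-M. Nguyen, Some new characterizations of Sobolev spaces, *J. Funct. Anal.* 237 (2006).

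[NT] Q. H. Nguyen, L. X. Truong, Higher regularity of homogeneous gradient compositions for $p$-Laplace-type equations, arXiv:2608.11586.

[Si] J. Simon, Régularité de la solution d'un problème aux limites non linéaires, *Ann. Fac. Sci. Toulouse Math.* 3 (1981).

[SM] J. Scott, T. Mengesha, A fractional Korn-type inequality, *Discrete Contin. Dyn. Syst.* 39 (2019), 3315–3343.

[T] H. Triebel, *Theory of Function Spaces*, Birkhäuser, 1983.

[U] K. Uhlenbeck, Regularity for a class of non-linear elliptic systems, *Acta Math.* 138 (1977).
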